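\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bW}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fF}{\mathfrak F}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tav}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Conversion of work into heat in an anharmonic chain with velocity flips}
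\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an unpinned chain of $N$ anharmonic oscillators whose only bulk noise is a random flip of the velocities. One end touches a heat bath. The other is pulled by a constant tension and shaken by a periodic force of amplitude $N^{-1/2}$. We prove that, in the diffusive scaling, every limit point of the stretch and energy profiles is a weak solution of a coupled system of nonlinear diffusion equations, with the Green--Kubo conductivity. The periodic force produces a nonlinear boundary condition: it injects heat at a rate that depends on the temperature of the forced end and is given by a linear response formula. No smallness is assumed on the anharmonicity, the noise or the distance from equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

A force acting on the end of an elastic bar changes its energy in two ways. Slow pulling stores energy in the deformation, and friction later degrades part of it. Fast shaking heats the bar directly. Komorowski, Olla and Simon \cite{KOS} derived both effects from the harmonic chain with random velocity flips. There the mean stretches and velocities solve a closed linear system, so the work does not depend on the temperature. Our goal is to treat the same system with nonlinear springs, for which the thermal state acts back on the mechanical one.

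Let $r(t,u)$ and $e(t,u)$, $u\in[0,1]$, be the macroscopic stretch and energy. Let $\tau$ and $T$ be the corresponding equilibrium tension and temperature, and let $\gamma$ be the flip rate. We obtain the system
\begin{equation}\label{pde}
\partial_tr=\frac1{2\gamma}\partial_{uu}\tau,\qquad
\partial_te=\partial_u\Big(\kappa\,\partial_uT+\frac1{2\gamma}\tau\,\partial_u\tau\Big),
\end{equation}
where $\kappa=\kappa(r,e)$ is the Green--Kubo conductivity. With a bath at temperature $T_-$ on the left and a tension $\bar F$ on the right, the boundary conditions are
\begin{equation}\label{bc}
\begin{aligned}
\tau(t,0)&=0,& T(t,0)&=T_-,\\
\tau(t,1)&=\bar F,& \kappa\,\partial_uT(t,1)&=\bW\big(T(t,1)\big).
\end{aligned}
\end{equation}
The last one describes the conversion of periodic work into heat. The function $\bW$ is determined by the velocity autocorrelation of the last atom of a half-infinite chain in equilibrium.

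\medskip

Bulk equations of this type were predicted for the anharmonic chain in \cite{Olla}. For harmonic springs they were studied in \cite{Simon,KOS18}, and periodic forcing was treated in \cite{KLO,KOS}; see also the survey \cite{KLOS}. A law of large numbers for the pinned harmonic chain appeared recently in \cite{KOS26}. For anharmonic chains with flips, the ergodicity of the infinite system goes back to \cite{FFL}, and the existence of the Green--Kubo limit to \cite{BO}. Equilibrium fluctuations were obtained in \cite{OS} with a stronger noise, which also moves the positions. A weak coupling limit was obtained in \cite{LO}. As explained in \cite{Olla,KOS26}, two obstacles stand in the way of a non-equilibrium result. The non-gradient method of Varadhan \cite{Var} needs a spectral gap and a sector condition, which the flips do not provide. Moreover, the entropy does not control the energy current at large energies.

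We keep the general scheme of \cite{GPV,Var} and add three ingredients.
\begin{itemize}
\item A Liouville theorem for the linearized stationary equation gives the fluctuation-dissipation relation with no sector condition. Its proof combines H\"ormander's group commutators \cite{Hor} with a coarse graining in the spirit of \cite{GOVW} and the Helffer--Sj\"ostrand equation \cite{HS}.
\item A two-point identity turns the entropy production into a fourth moment bound.
\item A time reversal argument gives a second Liouville theorem, at nonzero frequency, which identifies the work.
\end{itemize}

We do not prove uniqueness for \eqref{pde}--\eqref{bc}, because we only know that $\kappa$ and $\bW$ are continuous. The convergence is therefore along subsequences. Our potentials have quadratic growth, so the quartic FPUT chain is not covered.

\medskip

The model and the results are stated in Section \ref{s:def}. Section \ref{s:id} collects algebraic identities. Moment bounds and local equilibrium are proved in Sections \ref{s:ent} and \ref{s:le}. The work is computed in Section \ref{s:work}. In Section \ref{s:mac} we derive the macroscopic equations from the bulk Liouville theorem, whose proof is postponed to Section \ref{s:liou}. The Appendix contains facts about microcanonical measures.

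\section{Definition of the dynamics and results}\label{s:def}

\subsection{Description of the model}

A configuration consists of stretches $r_1,\dots,r_N$ and momenta $p_0,\dots,p_N$. We set
\[
\cE_x=\tfrac12p_x^2+V(r_x),\qquad \rho_x=(r_x,\cE_x),\qquad \mathcal H_N=\sum_{x=0}^N\cE_x,
\]
with $r_0=0$.

\begin{assumption}[Potential]\label{a:V}
$V$ is smooth, $V(0)=V'(0)=0$, $\inf V''>0$, and the derivatives of $V$ of order at least two are bounded. For some $\alpha>0$, the function $V'(r)-\alpha r$ is bounded and $V''(r)\to\alpha$ as $|r|\to\infty$.
\end{assumption}

An example is $V(r)=r^2/2+a(\sqrt{1+r^2}-1)$, for any $a>-1$. Define
\begin{equation}\label{X}
X_x=p_x(\partial_{r_x}-\partial_{r_{x+1}})+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x},
\end{equation}
with $\partial_{r_0}=\partial_{r_{N+1}}=0$ and $V'(r_{N+1}):=\bar F$. The Liouville operator is $A=\sum_xX_x$. Let $\sigma_x$ change the sign of $p_x$. The generator at time $t$ is $L+N^{-1/2}\cF(t)\partial_{p_N}$, where
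\[
L=A+\gamma\sum_{x=1}^N(\sigma_x-1)+2\gamma\big(T_-\partial_{p_0}^2-p_0\partial_{p_0}\big).
\]
Here $\gamma,T_->0$ and $\bar F\in\R$. The real periodic force is
\[
\cF(t)=\sum_{\ell\ne0}\widehat\cF(\ell)e^{i\ell\nu_0t},\qquad \nu_0>0,\quad \sum_\ell|\widehat\cF(\ell)|<\infty.
\]
For $V=r^2/2$ this is the model of \cite{KOS}. The energy current is $j_x=-p_xV'(r_{x+1})$. The work up to macroscopic time $t$ is the random variable
\[
W_N(t)=\frac1N\int_0^{N^2t}\big(\bar F+N^{-1/2}\cF(s)\big)p_N(s)\,ds.
\]

The Gibbs measure $\mu_{\tau,T}$ is the product measure with one-site density proportional to $\exp\{-(\cE_x-\tau r_x)/T\}$. The mean $\rho=(r,e)$ of $\rho_x$ defines a diffeomorphism from $\R\times(0,\infty)$ onto $\cO=\{e>V(r)\}$. We write $\av g_\rho$ or $\hat g(\rho)$ for the expectation. The boundary of $\cO$ corresponds to $T=0$ and to Dirac measures.

We also write $L$ for the generator $A+\gamma\sum_x(\sigma_x-1)$ on $\mathbb Z$, on a discrete torus, and on the half-line $x\le0$ with $V'(r_1):=\bar F$. The infinite dynamics exist because $V''$ is bounded \cite{LLL}.

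\subsection{Formulation of results}

\subsubsection{Transport coefficients}
On a torus with $m$ sites put $J=\sum_x(j_x+\tau p_x)$. Let $P_t$ be the semigroup of the half-line. For $\lambda>0$ and real $\nu\ne0$ define
\[
\kappa_{m,\lambda}(\rho)=\frac{\av{J\,(\lambda-L)^{-1}J}_\rho}{mT^2},\qquad
\Xi_{\nu,\lambda}(T)=\frac1T\int_0^\infty e^{(i\nu-\lambda)t}\av{p_0\,P_tp_0}_{\bar F,T}\,dt .
\]

\begin{theorem}[Conductivity and boundary response]\label{t:coef}
\begin{enumerate}
\item[(i)] $\kappa_{m,\lambda}$ converges as $m\to\infty$ and $\lambda\to0$, in any manner. The limit $\kappa$ is positive, bounded and continuous on $\cO$.
\item[(ii)] $\Xi_{\nu,\lambda}$ converges as $\lambda\to0$. The limit $\Xi_\nu$ is continuous in $T>0$, and satisfies $|\Xi_\nu|\le1/(2\gamma)$ and $\operatorname{Re}\Xi_\nu>0$.
\end{enumerate}
\end{theorem}

The heating rate is the bounded continuous function
\begin{equation}\label{WQ}
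\bW(T)=\sum_{\ell\ne0}|\widehat\cF(\ell)|^2\operatorname{Re}\Xi_{\ell\nu_0}(T).
\end{equation}

\subsubsection{Macroscopic evolution and work}

\begin{assumption}[Initial distribution]\label{a:in}
The relative entropy of the initial law with respect to $\mu_{0,T_-}$ is at most $CN$. The measure $N^{-1}\sum_x\rho_x\delta_{x/N}$ converges weakly, in probability, to $(r_{\rm in},e_{\rm in})\,du$, where $r_{\rm in}$ and $e_{\rm in}$ are given integrable functions.
\end{assumption}

Fix $t_*>0$.

\begin{definition}\label{d:weak}
A function $\rho=(r,e)\in L^2([0,t_*]\times[0,1])$ with values in $\cO$ is a weak solution of \eqref{pde}--\eqref{bc} if the following holds. The functions $\partial_u\tau$, $\tau\partial_u\tau$ and $\partial_uT$ are integrable. For almost every $t$ we have $T(t,1)>0$, the first three conditions in \eqref{bc} hold, and
\begin{align}
\int_0^1\psi\,(r(t)-r_{\rm in})\,du&=-\frac1{2\gamma}\int_0^t\!\!\int_0^1\psi'\,\partial_u\tau\,du\,ds,\label{w1}\\
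\int_0^1\varphi\,(e(t)-e_{\rm in})\,du&=-\int_0^t\!\!\int_0^1\varphi'\Big(\kappa\partial_uT+\frac{\tau\partial_u\tau}{2\gamma}\Big)du\,ds+\varphi(1)W(t)\label{w2}
\end{align}
for all $\psi,\varphi\in C^1[0,1]$ with $\psi(0)=\psi(1)=\varphi(0)=0$. Here
\begin{equation}\label{Wlim}
W(t)=\bar F\int_0^1u\,(r(t)-r_{\rm in})\,du+\frac{\bar F^2t}{2\gamma}+\int_0^t\bW(T(s,1))\,ds .
\end{equation}
\end{definition}

For a smooth solution, the first two terms of \eqref{Wlim} add up to the mechanical work $\frac{\bar F}{2\gamma}\int_0^t\partial_u\tau(s,1)\,ds$, and \eqref{w2} contains the last condition of \eqref{bc}. Let
\[
\pi_N=\frac1N\sum_x\rho_x(N^2t)\,\delta_{x/N}(du)\,dt .
\]

\begin{theorem}[Limit of stretch, energy and work]\label{t:main}
Suppose that Assumptions \ref{a:V} and \ref{a:in} hold. Every subsequence of $(\pi_N,W_N)$ has a further subsequence that converges in law, for the weak topology of measures on $[0,t_*]\times[0,1]$ and the norm topology of $L^1[0,t_*]$. The limit is $(\rho\,du\,dt,W)$, where $\rho$ is almost surely a weak solution of \eqref{pde}--\eqref{bc} and $W$ is given by \eqref{Wlim}.
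\end{theorem}

\begin{remark}
If the weak solution is unique, the whole sequence converges in probability. For $V=r^2/2$ the decompositions below are explicit. They give $\kappa=1/(4\gamma)$ and the constant $\bW$ of \cite{KOS}. No hypothesis on the low modes of the initial law is used.
\end{remark}

Theorem \ref{t:coef}(ii) is proved in Section \ref{s:work}. Theorems \ref{t:coef}(i) and \ref{t:main} are proved in Section \ref{s:mac}.

\section{Local identities}\label{s:id}

Let $\cC$ be the space of smooth local functions whose derivatives of all orders grow at most polynomially. We write $\theta_x$ for the shift, $\nabla g=\theta_1g-g$, and $D$ for the gradient in the configuration variables. A function is \emph{odd at $x$} if it is odd in $p_x$. We write $g=o(\cE^a)$ if $|g|\le\delta\cE^a+C_\delta$ for every $\delta>0$, where $\cE$ is the energy of a fixed finite set of sites.

Let $G^\pm$ be the even and odd parts of $G$ in $p_x$. The field $X_x$ reverses the parity at $x$, while $L-X_x$ preserves it. Hence
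\begin{equation}\label{Gam}
X_xG=LG^-+\Gamma_xG,\qquad \Gamma_xG:=X_xG^+-(L-X_x)G^-,
\end{equation}
and $\Gamma_xG$ is odd at $x$. Next, put $R_{xy}=p_x\partial_{p_y}-p_y\partial_{p_x}$. As in \cite{FFL}, we use the commutator
\begin{equation}\label{comm}
[X_x,X_{x+1}]=V''(r_{x+1})R_{x,x+1}.
\end{equation}
It gives $R_{x,x+1}G=[X_x,X_{x+1}]\big(G/V''(r_{x+1})\big)$. Let $\mathsf r$ be a rotation of $(p_x,p_{x+1})$. Integrating in the angle, we see that
\begin{equation}\label{rot}
G\circ\mathsf r-G=X_xF+X_{x+1}F',
\end{equation}
with $F,F'$ linear in $G$ and $DG$.

\subsection{Gradients of functions of the stretch}

\begin{lemma}\label{l:abel}
For $k=k(r)\in\cC$ there is $F^k(r_0,r_1,p_0)\in\cC$, odd at $0$ and linear in $k$, such that $X_0F^k=k(r_1)-k(r_0)$. Its derivatives are bounded by derivatives of $k$ times polynomials. Let $\fa=|r_0-r_1|+|p_0|$, and let $m$ be the supremum of $|k'|$ within distance $C\fa$ of $r_0$. Then
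\[
|F^k|\le C\min(\fa m,\sup|k|),\qquad |DF^k|\le Cm .
\]
If $k'\to0$ at infinity, then $DF^k\to0$ at infinity.
\end{lemma}

\begin{proof}
Put $s=(r_0+r_1)/2$, $y=(r_0-r_1)/2$ and $P(y)=V(s+y)+V(s-y)-2V(s)$. The flow of $X_0$ fixes $s$ and is the motion in the even well $P$. Its period is bounded above and below, and its amplitude is of order $\fa$. Since $k(r_1)-k(r_0)$ is odd in $y$, it equals $-P'(y)M(s,P(y))$. The function $M$ is smooth, with polynomial bounds, because $P'(y)^{-1}\partial_y$ preserves smooth even functions. Set
\[
F^k=\int_0^{p_0}M\big(s,P(y)+\tfrac12(p_0^2-v^2)\big)\,dv .
\]
As $P+p_0^2/2$ is conserved, $X_0F^k=-P'M$. Thus $F^k$ is the time integral of $k(r_1)-k(r_0)$ since the last turning point. The integrand is $O(\fa m)$, and the flow is Lipschitz on bounded time intervals. The turning time has gradient $O(1/\fa)$, because the force there is of order $\fa$. This gives the bounds. In the bound for $DF^k$, one may replace $m$ by the averages of $|k'|$ along the orbit and over the range of the orbit. If $k'\to0$, these averages vanish at infinity.
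\end{proof}

With $h^k=\Gamma_0F^k$, which is odd at $0$, we obtain
\begin{equation}\label{grad}
\nabla k(r_0)=LF^k+h^k,\qquad |h^k|\le Cm\big(\fa+|p_{-1}|+|p_1|\big).
\end{equation}

\begin{lemma}[Current at large energies]\label{l:hot}
We have $j_0=-\nabla k_*+LF_*+j'$, where $k_*=(\alpha^2r_0^2+\alpha p_{-1}p_0)/(4\gamma)$, $|F_*|\le C(1+\cE)$, and $j'\in\cC$ is odd at $0$ with $j'=o(\cE)$.
\end{lemma}

\begin{proof}
We have $F^{V'}=p_0$. For $k=r^2$ it follows that
\[
F^k=(r_0+r_1)\big(p_0/\alpha+F^{r-V'/\alpha}\big).
\]
The last assertion of Lemma \ref{l:abel} then gives
\[
\alpha h^k=2\gamma(r_0+r_1)p_0-\nabla(p_{-1}p_0)+o(\cE).
\]
On the other hand,
\[
j_0=-\tfrac14Lp_0^2-\tfrac12p_0\big(V'(r_0)+V'(r_1)\big),
\]
and the last term is $-\frac\alpha2(r_0+r_1)p_0+o(\cE)$. Both error terms are odd at $0$. Eliminate $(r_0+r_1)p_0$ and use \eqref{grad}.
\end{proof}

\subsection{Functions with zero microcanonical mean}

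A \emph{box} $B$ consists of $\ell\ge3$ consecutive stretches, the $\ell-1$ momenta between them, and possibly one of the two end momenta. It is \emph{closed} if it has no end momentum. An \emph{end box} of the finite chain contains $p_0$ or $p_N$. A \emph{leaf} is a level set of the total stretch and energy of $B$. Its \emph{excess} is its energy minus the least energy compatible with its stretch. We write $E_B$ for the microcanonical average over the leaves.

\begin{lemma}\label{l:box}
Let $B$ be a closed box or an end box. Let $g$ be a smooth function of its variables, supported on a compact family of leaves of positive excess, with $E_Bg=0$. Then $g=\sum_xX_xF_x$, where the $F_x$ are smooth, compactly supported functions of the same variables. If the leaves have excess at least $1$ and energy at most $\ell^2$, then
\[
\sum_x\big(\|F_x\|+\|DF_x\|\big)\le\ell^C\|g\|^{1/2}|g|_k^{1/2}
\]
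for universal exponents $C,k$. Here $\|\cdot\|$ is the $L^2$ norm for a Gibbs measure, and $|g|_k$ is the largest supremum of a derivative of order at most $k$.
\end{lemma}

\begin{proof}
Let $H$ be the energy of $B$. Let $\partial_a$ range over the $\partial_{p_x}$ and the $\partial_{r_x}-\partial_{r_{x+1}}$ of $B$, and put $Y_{ab}=\partial_aH\,\partial_b-\partial_bH\,\partial_a$. These fields have zero divergence. By Lemma \ref{l:ell}, $g=\operatorname{div}Z$ with $Z=\sum Z_a\partial_a$ tangent to the leaves. Hence $g=\sum_{a,b}Y_{ab}c_{ab}$, where $c_{ab}=Z_b\,\partial_aH/\sum_{a'}(\partial_{a'}H)^2$.

By \eqref{rot}, $G\circ\pi-G$ has the required form whenever $\pi$ is a product of quarter turns of neighbouring momenta. Conjugating $R_{x,x+1}$ and $X_x$ by such maps gives, up to sign, all $R_{xy}$ and all
\[
D_{xy}=p_y(\partial_{r_x}-\partial_{r_{x+1}})+(V'(r_{x+1})-V'(r_x))\partial_{p_y}.
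\]
The remaining $Y_{ab}$ are the brackets $\pm[D_{xz},D_{yz}]$. The construction uses a bounded number of derivatives and polynomially many terms. The estimate follows from Lemma \ref{l:ell} and from $\|\partial^aG\|^2\le\ell^C\|G\|\,|G|_{2|a|}$, which is an integration by parts.
\end{proof}

\subsection{Cutting off a relation}\label{ss:cut}

A \emph{relation at frequency $\nu$} is an identity
\begin{equation}\label{rel}
\sum_xh_x=(i\nu+L)F,
\end{equation}
where $F,h_x\in\cC$, the sum is finite, and $h_x$ is odd at $x$. Let $\chi$ be a smooth cutoff of the energy of a closed box that contains all these variables in its interior. On the half-line we use an end box and the energy minus $\bar F$ times the stretch. Then
\[
(i\nu+L)(\chi F)=\sum_x\chi h_x+F\,A\chi,
\]
and $A\chi$ is a sum of currents, odd at the sites just outside the box. So this is again a relation, and it converges to \eqref{rel} in $L^2$ as the cutoff level grows. Now cut off a second time, in a larger box and at a high level. We find that \emph{every relation is an $L^2$ limit of relations with compactly supported $F$ and with $|h_x|\le C+\delta|p_x|$.} Here $\delta$ is as small as we wish, and the last term is needed for at most two sites.

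\section{Moment bounds from entropy production}\label{s:ent}

From now on the finite chain is speeded up by $N^2$. Fix a large $K$. Let $\ft=\ft_N$ be the first time at which $\mathcal H_N/N$ or $W_N$ is at least $K$, or $t_*$ if this comes earlier. Put $\tav f=\bE\int_0^\ft f\,ds$. Until the end of Section \ref{s:mac}, constants may depend on $K$ unless we say otherwise.

\begin{lemma}\label{l:odd}
Let $h_x(s,\cdot)$ be odd at $x$, and bounded by a power of $N$ on $\{\mathcal H_N\le KN\}$. Then
\begin{equation}\label{odd}
\bE\sup_{t\le\ft}\Big|\int_0^t\sum_xh_x\,ds\Big|\le C\tav{N^{-1}\textstyle\sum_xh_x^2}^{1/2}+Ce^{-N/2}.
\end{equation}
For any finite set of such families $h^a$, with $C$ independent of their number,
\begin{equation}\label{odd2}
\limsup_N\bE\max_a\int_0^\ft\sum_x\Big(h^a_x-\frac{(h^a_x)^2}{2\gamma N}\Big)ds\le C .
\end{equation}
Finally, with $C$ independent of $K$,
\begin{equation}\label{supE}
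\limsup_N\bP\Big(\sup_{t\le\ft}\big(\mathcal H_N/N-2W_N\big)\ge a\Big)\le C/a .
\end{equation}
\end{lemma}

\begin{proof}
We work in $L^2(\mu_{0,T_-})$. The symmetric part of the generator is the noise plus multiplication by $(\bar F+N^{-1/2}\cF)p_N/(2T_-)$. The Dirichlet form of the noise is at least $\frac\gamma2\sum_{x=0}^N\|\psi-\sigma_x\psi\|^2$; at $x=0$ this is the Gaussian Poincar\'e inequality. Oddness gives
\[
\av{h_x\psi^2}\le\|\psi-\sigma_x\psi\|\,\av{h_x^2\psi^2}^{1/2}.
\]
Start the process from $\mu_{0,T_-}$. For real $a$, the Feynman--Kac bound \cite[Appendix 1]{KL} yields
\[
\bE\Big[G\exp\Big\{\int_0^t\sum_x\Big(aNh_x-\frac{a^2h_x^2}{2\gamma}\Big)ds-\frac{NW_N(t)}{2T_-}\Big\}\Big]\le\|G\|,
\]
where $G$ is evaluated at time $t$. Sum over a time grid of mesh $e^{-N}$, and apply the entropy inequality with Assumption \ref{a:in}. Before $\ft$ we have $W_N\le K$, and oscillations within a mesh are negligible. The choice $G=1$ gives \eqref{odd2}, and gives \eqref{odd} after optimizing in $a$. The choice $h=0$ and $G=\exp\{\mathcal H_N/(4T_-)\}$, for which $\|G\|\le C^N$, gives \eqref{supE}.
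\end{proof}

We shall combine this lemma with Dynkin's formula. Up to the forcing term, $\int_0^tLF\,ds$ equals $N^{-2}$ times the increment of $F$ minus a martingale. Write $F_z^k=\theta_zF^k$ and $h^k_z=\theta_zh^k$. For $y<y'$ and $x\notin[y,y']$, \eqref{grad} gives the two-point identity
\begin{equation}\label{two}
k(r_x)\big(k(r_{y'})-k(r_y)\big)=\sum_{z=y}^{y'-1}\Big\{L\big(k(r_x)F^k_z\big)+k(r_x)h^k_z-F^k_z\,Ak(r_x)\Big\}.
\end{equation}
The last two terms are odd at $z$, since $z\ne x,x-1$.

\begin{proposition}[Moment bounds]\label{p:mom}
The quantities $m_4=\tav{N^{-1}\sum_x\cE_x^2}$ and $m_2=\max_x\tav{\cE_x}$ are bounded uniformly in $N$.
\end{proposition}

\begin{proof}
Both are finite, since $\cE_x\le KN$. Take $k=r^2$. By \eqref{grad} and \eqref{odd}, $|\tav{r_x^2-r_y^2}|\le C(1+\sqrt{m_4})$. Averaging over $y$ gives the same bound for $\tav{r_x^2}$. For $1\le x\le N$ we have
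\[
L(p_xr_x)=p_x^2+r_x\big(V'(r_{x+1})-V'(r_x)\big)-p_x(p_{x-1}+2\gamma r_x),
\]
and the last term is odd at $x$. Also $Lp_0^2=2p_0V'(r_1)+4\gamma(T_--p_0^2)$. These identities bound $\tav{p_x^2}$, so $m_2\le C(1+\sqrt{m_4})$.

Next, average \eqref{two} over $x\le N/2$ and $y'>x$, with $y=x+1$. Do the same symmetrically on the right half. The averages of $r_x^2$ and of $|Ar_x^2|$ are $O(K)$, and $|F_z^k|+|h_z^k|$ is bounded by the energy near $z$. Hence
\begin{equation}\label{off}
\tav{N^{-1}\textstyle\sum_xr_x^2r_{x+1}^2}\le C(1+\sqrt{m_4}).
\end{equation}

In the notation of Lemma \ref{l:abel}, $g=r_0^2r_1^2=(s^2-y^2)^2$. During each period of the flow of $X_0$, $|y|$ spends a fixed fraction of the time below a quarter of its amplitude, and a fixed fraction above three quarters. So the average $\bar g$ of $g$ along the flow over a fixed, long time interval satisfies
\[
\bar g\ge c(r_0^2+r_1^2+p_0^2)^2.
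\]
Moreover $\bar g-g=X_0F$, where $F$ is a weighted time integral of $g$. Since the flow is Lipschitz, $|F|+|\Gamma_0F|\le C(1+\cE)^2$. By \eqref{Gam} and \eqref{odd},
\[
\big|\tav{N^{-1}\textstyle\sum_x\theta_x(\bar g-g)}\big|\le C+CN^{-1}\tav{N^{-1}\textstyle\sum_x\cE_x^4}^{1/2}\le C(1+\sqrt{m_4}).
\]
Finally $N^{-1}\tav{p_0^4+p_N^4}\le Cm_2$. With \eqref{off} we get $m_4\le C(1+\sqrt{m_4})$.
\end{proof}

Thus local functions that are $o(\cE^2)$ are uniformly integrable in the space-time average. Those that are $o(\cE)$ are uniformly integrable in the time average at each site.

\section{Local equilibrium and boundary values}\label{s:le}

Let $\eta_\varepsilon$ be a smooth mollifier supported in $(-\varepsilon,\varepsilon)$. For $u\in[\varepsilon,1-\varepsilon]$ put
\[
\rho^\varepsilon_N(s,u)=N^{-1}\sum_x\eta_\varepsilon(u-x/N)\rho_x(s).
\]
Below, $\chi$ denotes a constant, or a smooth compactly supported function of $\rho_N^\varepsilon(s,u)$. It is even in all momenta. Before $\ft$ it satisfies
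\begin{equation}\label{chi}
|X_y\chi|\le C_\varepsilon N^{-2}(1+\cE_y+\cE_{y+1}),\qquad |A\chi|\le C_\varepsilon/N .
\end{equation}

\subsection{Replacement estimates}

Let $g=o(\cE)$ be a continuous function on a closed box or an end box $B$ of fixed size. Then, uniformly in the position of $B$,
\begin{equation}\label{one}
\bE\sup_{t\le\ft}\Big|\int_0^t\chi\,(g-E_Bg)\,ds\Big|\to0,\qquad
\bE\sup_{t\le\ft}\Big|\int_0^t\chi\,e^{i\nu N^2s}g\,ds\Big|\to0\quad(\nu\ne0).
\end{equation}
Indeed, by uniform integrability and continuity we may take $g$ smooth and supported on a compact family of leaves. In the first limit we may also remove the leaves of small excess, on which $g-E_Bg$ is small. Lemma \ref{l:box} and \eqref{Gam} then write $g-E_Bg$ as $LF$ plus odd functions of size $C(1+\sqrt\cE)$. By \eqref{odd} these contribute $O(N^{-1/2})$.

For the second limit, write $g$ as its average $\Pi g$ over the signs of all momenta, plus a sum of odd functions. Then use
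\begin{equation}\label{osc}
i\nu\,\Pi g=(i\nu+L)\Pi g-\sum_xX_x\Pi g
\end{equation}
away from the bath, which is the only case we need.

Let $\bar g^\ell_x$ and $\rho_x^\ell$ be averages over $\ell$ sites around $x$. Apply \eqref{one}, after truncation, to the function $|\bar g^\ell_x-\hat g(\rho^\ell_x)|$ and use Lemma \ref{l:clt}. This is the one-block estimate: $\tav{|\bar g^\ell_x-\hat g(\rho^\ell_x)|}\to0$ as $N\to\infty$ and then $\ell\to\infty$. It holds uniformly in $x$ if $g=o(\cE)$, and on average in $x$ if $g=o(\cE^2)$.

For $k\in C_c^\infty(\R)$, \eqref{two}, \eqref{odd} and the bound on $m_2$ give
\[
\big|\tav{k(r_x)(k(r_{y'})-k(r_y))}\big|\le C\big(|y-y'|/N\big)^{1/2}.
\]
So the numbers $\tav{k(r_x)k(r_y)}$, for $x\ne y$ in a window of length $\varepsilon N$, agree up to $O(\sqrt\varepsilon)$. Expanding the square, we get for $|x-y|\le\varepsilon N$
\[
\tav{(\bar k^\ell_x-\bar k^\ell_y)^2}\le C(\sqrt\varepsilon+1/\ell).
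\]
The functions $\hat k$ separate the points of $\overline\cO$, and $\rho_x^\ell$ is tight. We obtain the two-block estimate: for each $\delta>0$,
\begin{equation}\label{twob}
\lim_{\varepsilon\to0}\limsup_{\ell\to\infty}\limsup_{N\to\infty}\sup_{|x-y|\le\varepsilon N}\tav{\mathbf 1\{|\rho_x^\ell-\rho_y^\ell|>\delta\}}=0 .
\end{equation}

\subsection{The limit profile}

The currents $-p_x$ and $j_x$ are odd at $x$. By \eqref{odd} and the bound on $m_4$, the increments of $\rho^\varepsilon_N$ over a time $\delta$ have expected $L^1(ds)$ norm $O_\varepsilon(\sqrt\delta)$. So $\rho_N^\varepsilon\mathbf 1_{s<\ft}$ is tight in $L^1(ds;C^1)$. By \eqref{twob} and uniform integrability, it is close in $L^1$ to $\rho_x^\ell$, and hence to $\rho_N^{\varepsilon'}$.

Pass to a subsequence and use Skorokhod's representation. We obtain a limit time $\ft$ and a profile $\rho(s,u)\in\overline\cO$, $s<\ft$, with $\bE\iint e^2<\infty$, such that $\rho_N^\varepsilon\to\eta_\varepsilon*\rho$. For each continuous local $g=o(\cE^2)$,
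\begin{equation}\label{LE}
\mathbf 1_{s<\ft_N}\,N^{-1}\sum_x\theta_xg\;\delta_{x/N}(du)\,ds\longrightarrow\mathbf 1_{s<\ft}\,\hat g(\rho)\,du\,ds
\end{equation}
weakly, in $L^1(\bP)$.

\begin{proposition}\label{p:reg}
Almost surely, $\partial_u\hat k(\rho)$ is integrable on $(0,\ft)\times(0,1)$ for $k=r,V,V',r^2,rV'$, and so are $\tau\partial_u\tau$ and $\partial_uT$. For almost every $s<\ft$, $\rho(s,\cdot)$ is a continuous map from $[0,1]$ to $\cO$, and the first three conditions in \eqref{bc} hold. If $g=o(\cE)$ is a continuous local function at the end $u_*\in\{0,1\}$, then, uniformly in $t$ and in $L^1(\bP)$,
\begin{equation}\label{trace}
\int_0^{t\wedge\ft_N}\chi\,g\,ds\longrightarrow\int_0^{t\wedge\ft}\chi\,\hat g(\rho(s,u_*))\,ds .
\end{equation}
\end{proposition}

\begin{proof}
Call these five functions $k^a$. Let $\varphi_a(s,u)$ be smooth and compactly supported in $0<u<1$. Apply \eqref{odd2} to $\sum_a\varphi_ah_x^{k^a}$, and use \eqref{grad} and \eqref{LE}. Do this first for truncations of the $k^a$ with bounded derivative, for which $(h^k)^2\le C(1+\cE)$. Then remove the truncation by dominated convergence, using $\av{\cE_0^2}_\rho\le C(1+e^2)$. We get
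\begin{equation}\label{en}
\bE\sup_\varphi\iint\Big\{-\sum_a\partial_u\varphi_a\,\hat k^a(\rho)-\frac1{2\gamma}\Big\langle\Big(\sum_a\varphi_ah^{k^a}\Big)^2\Big\rangle_\rho\Big\}\le C .
\end{equation}
Under $\mu_{\tau,T}$, the momenta and the centred stretches are of order $\sqrt T$. So \eqref{grad} gives $\av{(h^k)^2}_\rho\le CT(1+e)$, and $\av{(h^k)^2}_\rho\le CT$ if $k'$ is bounded. By Riesz's theorem, $\partial_u\hat k^a\in\sqrt{T(1+e)}\,L^2$, and $\partial_ur,\partial_u\tau\in\sqrt T\,L^2$. Since $T+\tau^2+r^2\le C(1+e)$ and $T=\av{rV'}-r\tau$, the integrability claims follow. The pair $(r,\hat V)$ is a global coordinate on $\overline\cO$, smooth in $\cO$. Hence $\rho(s,\cdot)$ is continuous.

By approximation, \eqref{en} now holds for measurable $\varphi_a$, with the derivative placed on $\hat k^a$. Choose the combination $\psi(s,u)(r_0-r)(V'(r_0)-\tau)$. Its first term is $\psi\,\partial_uT$, and its second is at most $C\psi^2T^2$. Therefore
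\begin{equation}\label{logT}
\partial_uT\in T\,L^2 .
\end{equation}

To prove \eqref{trace}, use \eqref{one} and Lemma \ref{l:clt} to replace $g$ by $\hat g$ of the average over a large end box. Then use \eqref{twob} and the continuity of $\rho(s,\cdot)$.

Apply \eqref{trace} to $Lp_N=\bar F-V'(r_N)-2\gamma p_N$ and to $Lp_0=V'(r_1)-2\gamma p_0$. This gives $\tau(s,1)=\bar F$ and $\tau(s,0)=0$. Apply it to $L\phi(p_0)$ with $\phi=\sqrt{1+p^2}$. This gives $(T_--T)\av{\phi''}=0$ at $u=0$, so $T(s,0)=T_-$. By \eqref{logT}, $T(s,\cdot)$ is then positive on $[0,1]$.
\end{proof}

\section{The work of the external force}\label{s:work}

\subsection{A Liouville theorem at nonzero frequency}

In this subsection the chain is the half-line $x\le0$, the measure is $\mu_{\bar F,T}$, functions are complex valued, and $\nu\ne0$.

\begin{proposition}\label{p:bl}
The families $(h_x)$ that satisfy a relation \eqref{rel} are dense in the Hilbert space of families with $h_x$ odd at $x$ and $\sum_x\|h_x\|^2<\infty$.
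\end{proposition}

\begin{proof}
Let $(w_x)$ belong to this space, have norm at most one, and annihilate all relations. Then
\[
U\Big((i\nu+L)F+\sum_xh_x\Big)=\sum_x\av{w_xh_x}
\]
is well defined. Averaging the signs one at a time writes $G-\Pi G$ as an orthogonal sum of odd functions. Hence
\begin{equation}\label{UPi}
|U(G-\Pi G)|\le\|G\| .
\end{equation}
By \eqref{osc}, $U$ is defined on all of $\cC$. It extends continuously to the completion $\mathcal B$ of $\cC$ for the norm $\|G\|+\sum_xe^{|x|}\|D_xG\|_{L^4}$, where $D_x$ is the gradient in $(r_x,p_x)$. Since $V''$ is bounded, $e^{tA}$ and $P_t$ are bounded on $\mathcal B$. Approximation by finite chains gives, with $S=\sum_x(\sigma_x-1)$,
\[
U(e^{i\nu t}P_tG)=U(G),\qquad U(e^{i\nu t}e^{tA}G-G)=-\gamma\int_0^te^{i\nu s}U(Se^{sA}G)\,ds .
\]
For every $m\ge1$ we have $|U(SG)|\le C\sqrt m\,\|G\|+Ce^{-m}\|G\|_{\mathcal B}$.

Take $t=\pi/(2|\nu|)$. If $G=\Pi G$, time reversal gives $\Pi e^{tA}G=\Pi e^{-tA}G$. The phases $e^{\pm i\nu t}$ are opposite. Adding the identities for $t$ and $-t$, and using \eqref{UPi}, we obtain
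\begin{equation}\label{Ucr}
|U(G)|\le C\sqrt m\,\|G\|+Ce^{-m}\|G\|_{\mathcal B}.
\end{equation}
By \eqref{UPi} this holds for all $G\in\mathcal B$.

Let $\mathsf J$ reverse all momenta. Then $Q=\mathsf JP_t\mathsf JP_t=P_t^*P_t$ satisfies $0\le Q\le1$. By \eqref{UPi}, inserting $\mathsf J$ changes $U(G)$ by at most $2\|G\|$. Since $e^{-2i\nu t}=-1$, we get
\[
|U(G+QG)|\le4\|G\|.
\]
Put $G_k=2^{-k}(1-Q)^kG$. Then $G_k-G_{k+1}=(1+Q)G_k/2$, $\|G_k\|\le2^{-k}\|G\|$ and $\|G_k\|_{\mathcal B}\le C^k\|G\|_{\mathcal B}$. By \eqref{Ucr}, with $m$ a large multiple of $k$, $U(G_k)\to0$. Summing over $k$ gives $|U(G)|\le4\|G\|$.

So $U(G)=\av{uG}$ with $u\in L^2$, and $P_t^*u=e^{-i\nu t}u$. The norm of $P_t^*u$ is constant, so the Dirichlet form of $u$ vanishes. Thus $u$ is even in every momentum, and $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:coef}(ii)]
Let $v=(\lambda-i\nu-L^*)^{-1}p_0$, and let $v^x$ be its odd part at $x$. Then $T\,\Xi_{\nu,\lambda}=\av{vp_0}$ and
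\[
\lambda\|v\|^2+2\gamma\sum_x\|v^x\|^2\le\operatorname{Re}\av{vp_0}\le\sqrt T\,\|v^0\| .
\]
Hence the left side is bounded, and $|\Xi_{\nu,\lambda}|\le1/(2\gamma)$. For $F\in\cC$,
\begin{equation}\label{vF}
\av{v\,(i\nu+L)F}=\lambda\av{vF}-\av{p_0F}\longrightarrow-T\av{\partial_{p_0}F}.
\end{equation}
So if $p_0=(i\nu+L)F+\sum_xh_x$, then
\begin{equation}\label{XiF}
\limsup_{\lambda\to0}\big|\Xi_{\nu,\lambda}+\av{\partial_{p_0}F}\big|\le C\Big(T^{-1}\sum_x\|h_x\|^2\Big)^{1/2}.
\end{equation}
By Proposition \ref{p:bl} the right side can be made arbitrarily small, and it is continuous in $T$. This proves convergence and continuity.

If $\operatorname{Re}\Xi_\nu=0$, then $\sum_x\|v^x\|^2\to0$. For $F=p_0+(V'(r_0)-\bar F)/(i\nu)$, the function $(i\nu+L)F$ is a sum of odd functions. Then \eqref{vF} reads $0=-T$, a contradiction.
\end{proof}

We need a decomposition of $p_0$ with controlled growth. Let $\Delta$ be the Neumann Laplacian of the half-line. Let $(a_x)$ be the exponentially decaying solution of
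\[
(-\nu^2-2i\gamma\nu-\alpha\Delta)a=i\nu\delta_0,
\]
and put $c_x=\alpha(a_x-a_{x-1})/(i\nu)$. For the linear force $\alpha r$ and $\bar F=0$, the function $\sum_x(a_xp_x+c_xr_x)$ solves $(i\nu+L)F=p_0$. Truncate the sum far away, and treat the remaining linear terms in $r$ and the constants by \eqref{osc}. For any $\delta>0$ this gives
\begin{equation}\label{lin}
p_0=(i\nu+L)F_1+k+\sum_xb_xp_x,\qquad \sum_x|b_x|\le\delta .
\end{equation}
Here $F_1$ is local and affine, and $k=\sum_xk_x(r_x)$ is a finite sum of multiples of $V'(r_x)-\alpha r_x$. So $k$ is bounded and $k_x'\to0$ at infinity. By \eqref{osc},
\begin{equation}\label{dec}
\begin{gathered}
p_0=(i\nu+L)F+\sum_xh_x,\\
F=F_1+\frac k{i\nu}+F_2,\qquad h_x=b_xp_x-\frac{X_xk}{i\nu}-h^{(2)}_x,
\end{gathered}
\end{equation}
for any relation $\sum h_x^{(2)}=(i\nu+L)F_2$. By Proposition \ref{p:bl} and Section \ref{ss:cut}, given $T$ we can choose this relation so that $\sum\|h_x\|^2\le\delta^2\min(1,T)$, with $F_2$ compactly supported and $|h_x^{(2)}|\le C+\delta|p_x|$.

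\subsection{The limit of the work}

\begin{proposition}\label{p:work}
In probability, uniformly in $t\le\ft_N$,
\begin{gather}
N\int_0^tp_N\,ds-N^{-2}\sum_xx\big(r_x(t)-r_x(0)\big)-\frac{\bar Ft}{2\gamma}\to0,\label{mech}\\
N^{1/2}\int_0^t\cF(N^2s)\,p_N\,ds-\int_0^{t\wedge\ft}\bW(T(s,1))\,ds\to0.\label{fast}
\end{gather}
\end{proposition}

\begin{proof}
We have
\[
L\sum_xxr_x=(N+1)p_N-\sum_{x=0}^Np_x,\qquad L\sum_xp_x=\bar F-2\gamma\sum_xp_x.
\]
Dynkin's formula and the energy bound give \eqref{mech}.

For \eqref{fast} we use \eqref{odd} in the form
\begin{equation}\label{oddb}
\bE\sup_{t\le\ft_N}\Big|N^{1/2}\int_0^t\sum_xh_x\,ds\Big|\le C\tav{\textstyle\sum_x|h_x|^2}^{1/2}+o(1).
\end{equation}
With the bound on $m_2$, this reduces the problem to a single mode. We must show, for $\nu=\ell\nu_0$, that
\begin{equation}\label{mode}
N^{1/2}\int_0^te^{i\nu N^2s}p_N\,ds-\widehat\cF(-\ell)\int_0^{t\wedge\ft}\Xi_\nu(T(s,1))\,ds\to0 .
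\end{equation}

\textsc{Step 1 -- Large energies.} Fix $\delta$ and place \eqref{dec} at the end $N$. Let $\zeta$ be a smooth cutoff, at level $N^{3/4}$, of the energy of an end box that contains the variables of $k$ in its interior. Replace $k$ by $\zeta k$ in \eqref{dec}. The remainder $(1-\zeta)k$ is negligible, because $N^{1/2}\tav{1-\zeta}\le CN^{-1/4}$. Also $\tav{|X_x\zeta|^2}\le CN^{-3/4}$ and $|\partial_{p_N}\zeta|\le CN^{-3/8}$.

We claim that, for $y\in\{x-1,x\}$ and $0\le a\in C_c^\infty(\R)$,
\begin{equation}\label{zone}
\lim_{R\to\infty}\limsup_N\tav{\zeta\,a(r_x)\,p_y^2\,\mathbf 1_{|p_y|>R}}=0 .
\end{equation}
Let $c$ be a bounded primitive of $a$. Let $\psi$ be odd and nondecreasing, equal to $p$ for $|p|\ge R$ and to $0$ for $|p|\le R/2$, with $\psi'\le3$. Put $G=\zeta\,c(r_x)\psi(p_y)$. Then $\tav{|\Gamma_yG|^2}\le CN^{3/4}$, so $\tav{X_yG}\to0$ by \eqref{Gam} and \eqref{odd}. In $X_yG$, the derivative of $c$ gives $\pm\zeta a(r_x)p_y\psi(p_y)$. The derivative of $\psi$ contributes $O(1/R)$, by the Cauchy--Schwarz inequality. The derivative of $\zeta$ contributes $o(1)$. This proves \eqref{zone}.

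Since $k_x'\to0$ at infinity, the functions $|\zeta X_xk|^2$ are asymptotically uniformly integrable. So $\sum|h_x|^2$ is uniformly integrable up to an error $C\delta^2m_2$. Up to that error, \eqref{trace} applies to it.

\textsc{Step 2 -- Choice of the corrector.} Take a compact interval of temperatures. Cover it by finitely many intervals, on each of which one choice $(F^a,h^a)$ in \eqref{dec} satisfies $\sum\|h^a_x\|^2\le2\delta^2\min(1,T)$. Let $\chi_a$ be a subordinate partition of unity, evaluated at $\rho_N^\varepsilon(s,1-2\varepsilon)$. On the remainder $1-\sum\chi_a$ use \eqref{dec} with $F_2=0$.

Multiply \eqref{dec} by $N^{1/2}\chi_ae^{i\nu N^2s}$, integrate in time, and sum over $a$. Let $N\to\infty$ and then $\varepsilon\to0$. By \eqref{oddb} and Step 1, the odd terms contribute $O(\delta)$ once the compact interval is large enough. Here we use that $0<T(s,1)<\infty$ for almost every $s$.

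By Dynkin's formula and \eqref{chi}, the term $(i\nu+L)F^a$ contributes
\[
-\int_0^t\chi_a\,e^{i\nu N^2s}\cF(N^2s)\,\partial_{p_N}F^a\,ds+o(1).
\]
The function $\partial_{p_N}F^a$ is bounded. By \eqref{one} only the resonant Fourier mode survives. By \eqref{trace} the limit is $-\widehat\cF(-\ell)\int\chi_a\av{\partial_{p_N}F^a}_{\bar F,T(s,1)}\,ds$. Now \eqref{XiF} gives \eqref{mode} up to $O(\delta)$.
\end{proof}

\section{The macroscopic equations}\label{s:mac}

\subsection{Fluctuation-dissipation relation}

Fix $\rho\in\cO$ and consider the chain on $\mathbb Z$ with its Gibbs measure. For a finite family $(h_x)$ put $[h]=\sum_x\theta_{-x}h_x$. Call a real $w\in L^2$, odd at $0$, \emph{admissible} if $\av{w[h]}=0$ for every relation \eqref{rel} with $\nu=0$. Then
\[
U\Big(LF+\sum_xh_x\Big)=\av{w[h]}
\]
is well defined. By \eqref{Gam}, \eqref{rot} and \eqref{grad}, its domain contains $\nabla r_0$ and $\nabla\cE_0$. One may think of $U$ as the first order correction to local equilibrium in a stationary state. The following result is proved in Section \ref{s:liou}.

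\begin{theorem}[Liouville theorem]\label{t:liou}
If $w$ is admissible and $U(\nabla r_0)=U(\nabla\cE_0)=0$, then $w=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:coef}(i)]
We construct two admissible functions. First, the functional
\[
g\mapsto\sum_x\big(x\av{r_x;g}+\av{p_xg}/(2\gamma)\big),
\]
where the semicolon denotes covariance, vanishes on $L\cC$. It gives $w=p_0/(2\gamma)$, with $U(\nabla k)=T\partial_\tau\hat k$ and $U(j_0)=-\tau T/(2\gamma)$.

Second, let $v=(\lambda-L^*)^{-1}J$ on the torus, and let $v^0$ be its odd part at $0$. Then
\begin{equation}\label{gk}
\lambda m^{-1}\|v\|^2+2\gamma\|v^0\|^2=T^2\kappa_{m,\lambda}=\av{v^0(j_0+\tau p_0)} .
\end{equation}
Since $\|j_0+\tau p_0\|^2=T^2\av{V''}$, we get $\kappa_{m,\lambda}\le\sup V''/(2\gamma)$. The functional
\[
g\mapsto\sum_xx\av{\cE_x-\tau r_x;g}-\av{vg}
\]
takes the value $-\lambda\av{vF}$ on $LF$. By translation invariance and \eqref{gk}, this is $O(\sqrt\lambda)$. So any weak limit $w$ of $-v^0$ is admissible. It satisfies $U(\nabla k)=T^2\partial_T\hat k$ and $U(p_0)=U(\nabla V')/(2\gamma)=0$. Hence $U(j_0)=-T^2\lim\kappa_{m,\lambda}$.

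By Theorem \ref{t:liou} this $w$ is unique, so $\kappa_{m,\lambda}$ converges. The same argument applies if the parameter also varies and tends to $\rho$; weak limits are then taken against $\cC$. Thus $\kappa$ is continuous. If $\kappa=0$, then \eqref{gk} forces $w=0$, which contradicts $U(\nabla\cE_0)\ne0$.
\end{proof}

By Theorem \ref{t:liou} the two functions just constructed span all admissible ones. So each admissible $w$ corresponds to a tangent vector to $\cO$, on which $U(\nabla k)=d\hat k$ and $U(j_0)=-\kappa\,dT-\tau\,d\tau/(2\gamma)$. For the current $j'$ of Lemma \ref{l:hot}, $U(j')$ is given by the continuous one-form
\[
\mathfrak b=-\kappa\,dT-\frac{\tau\,d\tau}{2\gamma}+d\hat k_* .
\]

\begin{lemma}\label{l:fd}
For $\rho_*\in\cO$ and $\delta>0$ there are $k\in C_c^\infty(\R)$, a bounded $F\in\cC$, and functions $h_x=o(\cE)$, odd at $x$, such that
\[
j'=\nabla k(r_0)+LF+\sum_xh_x .
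\]
Near $\rho_*$ they satisfy $\av{[h]^2}_\rho\le\delta^2$ and $|d\hat k-\mathfrak b|\le\delta$.
\end{lemma}

\begin{proof}
The forms $d\hat k(\rho_*)$ with $k\in C_c^\infty$ span the cotangent space. Choose $k$ with $d\hat k=\mathfrak b$ at $\rho_*$. Then $j'-h^k$ is orthogonal to every admissible $w$. So it lies in the closure of the functions $[h]$ that come from relations. Use the relations of Section \ref{ss:cut}, and continuity in $\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We continue with the subsequence of Section \ref{s:le}. Let $\varphi$ be smooth, with $\varphi(0)=0$ and $\varphi'$ compactly supported in $(0,1)$. For $t\le\ft_N$,
\[
\frac1N\sum_x\varphi(x/N)\big(\cE_x(t)-\cE_x(0)\big)=\int_0^t\sum_x\varphi'(x/N)\,j_x\,ds+\varphi(1)W_N(t)+o(1).
\]
Insert Lemma \ref{l:hot}. The term $LF_*$ is negligible, by Dynkin's formula and the bound on $m_4$. By \eqref{LE}, the gradient term converges to $-\iint\varphi'\,\partial_u\hat k_*(\rho)$.

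To treat $j'$, fix a compact set $\mathcal K\subset\cO$ and $\delta>0$. Cover $\mathcal K$ by finitely many neighbourhoods from Lemma \ref{l:fd}, contained in a fixed compact neighbourhood of $\mathcal K$. Let $(k^a,F^a,h^a)$ be their data and $\chi_a$ a subordinate partition of unity. Put $\chi_{a,x}=\chi_a(\rho_N^\varepsilon(s,x/N))$, and decompose $\chi_{a,x}\theta_xj'$ accordingly. We let $N\to\infty$ and then $\varepsilon\to0$, and examine each term.

\emph{The term $LF^a$} vanishes. Dynkin's formula leaves the sum of $\varphi'\,\theta_xF^a\,X_y\chi_{a,x}$ over $x$ and $y$. If $y$ is outside the support of $\theta_xF^a$, the summand is odd at $y$, and \eqref{odd} and \eqref{chi} apply. The other summands add up to $O_\varepsilon(1/N)$.

\emph{The terms $h^a$} can be regrouped into $\sum_x\varphi'\chi_{a,x}\theta_x[h^a]$, up to odd functions of size $O_\varepsilon((1+\cE)/N)$. Since $[h^a]^2=o(\cE^2)$, \eqref{odd} and \eqref{LE} bound their total contribution by $C\delta$.

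\emph{The gradient term} converges, after summation by parts, to
\[
\iint\varphi'\,\chi_a(\eta_\varepsilon*\rho)\,\partial_u\hat k^a(\rho).
\]
By Proposition \ref{p:reg} and the chain rule, the sum over $a$ tends to $\iint\varphi'\sum_a\chi_a(\rho)\,\mathfrak b(\partial_u\rho)$, up to an error that vanishes with $\delta$.

\emph{The remainder} $(1-\sum_a\chi_{a,x})\theta_xj'$ is odd at $x$. By \eqref{odd} and \eqref{LE} it contributes at most
\[
C\Big(\bE\iint\mathbf 1_{\rho\notin\mathcal K}\,(1+e^2)\Big)^{1/2}.
\]

Let $\delta\to0$ and then $\mathcal K\uparrow\cO$. The function $\mathfrak b(\partial_u\rho)$ is integrable, by Proposition \ref{p:reg}. Together with Proposition \ref{p:work}, this proves \eqref{w2} and \eqref{Wlim} for almost every $t<\ft$. The identity $2\gamma p_x=\nabla V'(r_x)-Lp_x$ gives \eqref{w1} in the same way. Since the fluxes are integrable, both identities extend to the test functions of Definition \ref{d:weak}.

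It remains to remove the stopping time. By Proposition \ref{p:work} and the bound on $\bW$, with probability tending to one,
\[
\sup_{t\le\ft_N}W_N(t)\le C(1+\sqrt K),
\]
where $C$ does not depend on $K$. For large $K$, the event $\ft_N<t_*$ therefore forces $\mathcal H_N/N-2W_N\ge K/2$ at time $\ft_N$. By \eqref{supE} its probability is at most $C/K+o(1)$. A diagonal argument in $K$ ends the proof. \qed

\section{Proof of the Liouville theorem}\label{s:liou}

The measure $\mu=\mu_{\tau,T}$ is fixed. We assume $\|w\|\le1$ and write $w_x=\theta_xw$. We shall represent $\av{wf}$, for a test function $f$, as the value of $U$ on a function $g$ of $O(n)$ sites with $\|g\|\le Cn^{-3/4}$. We then split $g$ into a rapidly oscillating part, a part that relaxes inside blocks, and a function of the block sums.

Exponents called $C$ or $k$ are universal. Constants called $C'$ may depend on auxiliary parameters, but never on $n$.

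\subsection{A functional in finite volume}

Let $\Lambda$ be the closed box on $[-7n,7n]$, and let $L_\Lambda$ be the part of $L$ indexed by its momenta. Let $\chi$ be a smooth function of the mean stretch and energy of $\Lambda$, supported in a small neighbourhood of $\rho$ and equal to $1$ near $\rho$. Then $\mu(\chi\ne1)\le e^{-cn}$. For smooth $g$ on $\Lambda$ define
\[
\cU(g)=U\big(\chi\,(g-E_\Lambda g)\big).
\]
This makes sense by Lemma \ref{l:box} and \eqref{Gam}. We have
\begin{align}
&\cU(h)=\av{w_x\chi h}\qquad\text{if $h$ is odd at $x$},\label{U1}\\
&|\cU(L_\Lambda F)|\le C|\partial_{\rm end}F|_0+e^{-cn}|F|_0,\label{U2}\\
&|\cU(g)|\le n^C\|g\|^{1/2}|g|_k^{1/2}.\label{U3}
\end{align}
Here $\partial_{\rm end}$ denotes the derivatives in the two extreme stretches. For \eqref{U2}, note that $\chi L_\Lambda F=L_\Lambda(\chi F)$, which differs from $L(\chi F)$ by two terms that are odd at the outer sites.

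We also use the standard consequence of the bound on $V''$. For any choice of signs, the flow of $\sum\pm X_x$ has derivatives of order $k$ bounded by $C_ke^{C_kt}$. Its first derivatives between sites at distance $d$ are at most $Ce^{Ct-d}$.

A sequence of functions of the sites in $[-5n,5n]$ is \emph{regular} if each norm $|\cdot|_k$ grows at most polynomially in $n$. It is \emph{negligible} if, in addition, its $L^2$ norm is smaller than every power of $n$. By \eqref{U3}, so is the value of $\cU$ on it.

\subsection{Local moves}

By \eqref{comm} and $[R_{xy},R_{yz}]=R_{xz}$, the field $\widetilde R_{xy}=a_{xy}R_{xy}$ is, up to sign, an iterated bracket of the $X_z$. Here $a_{xy}$ is the product of $V''$ over the bonds between $x$ and $y$. Moreover
\[
[X_x,\widetilde R_{xy}]=a_{xy}D_{xy}+(X_xa_{xy})R_{xy}.
\]
Let $\cY_m$ consist of the $X_x$ and of these two kinds of fields with $0<|x-y|\le m$. They preserve $\mu$ and the local energy, and their coefficients grow at most quadratically.

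\begin{lemma}\label{l:move}
Fix $m$ and $M_0$. Let $Y\in\cY_m$ and $G$ depend on the sites in $[-6n,6n]$, and let $|s|\le\beta\le1$. Suppose that $G$ vanishes when one of the variables of $Y$ exceeds $\beta^{-1/4}$ in modulus. Then
\[
|\cU(e^{sY}G-G)|\le C'\|G\|+C'n^C(\beta^{M_0}+e^{-cn})|G|_k .
\]
\end{lemma}

\begin{proof}
Let $d$ be the degree of the bracket $Y$, and let $\Sigma$ be the set of indices that occur in it. Take a large integer $M$, and let $B$ be the set of sites within distance $2M$ of $\Sigma$. Put $a_*=\sum_{x\in B}X_x$, and $a_y=a_*-2X_y$ for $y\in\Sigma$. Then $Y$ is a homogeneous Lie polynomial in these fields.

The free nilpotent group of step $M$ is generated by the one-parameter subgroups of its generators. As in \cite{Hor}, a dilation then gives real numbers $c_i$ and indices $y_i\in\Sigma\cup\{*\}$ such that, as formal series,
\begin{equation}\label{word}
\prod_i\exp(tc_ia_{y_i})=\exp(\pm t^dY)\quad\text{modulo }t^{M+1}.
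\end{equation}
Replacing every $a_y$ by $a_*$ shows that $\sum c_i=0$. Choose $t\ge0$ and the sign so that $\pm t^d=s$.

Let $L'$ be the part of $L_\Lambda$ indexed by the sites outside $B$, flips included. Define
\[
\cW=\prod_i\exp\big\{t|c_i|\big(\operatorname{sgn}(c_i)a_{y_i}+L'\big)\big\},
\]
and let $\cW_0$ be the same product with $a_*$ in place of each $a_{y_i}$. Every factor is conjugate to $\exp\{t|c_i|(a_*+L')\}$ by flips in $B$. The generator $a_*+L'$ differs from $L_\Lambda$ only by flips in $B$. So \eqref{U1} and \eqref{U2} give
\[
|\cU(\cW G-G)|+|\cU(\cW_0e^{sY}G-e^{sY}G)|\le C'\|G\|+C'e^{-cn}|G|_1 .
\]

It remains to estimate $\mathcal R=\cW G-\cW_0e^{sY}G$. Use the same flip times outside $B$ in both operators, and move the flips to the right. This gives $\cW=\bE[\cT\sigma]$ and $\cW_0=\bE[\cT_0\sigma]$. Here $\sigma$ is a product of flips outside $B$, which commutes with $Y$. The operators $\cT$ and $\cT_0$ are compositions with flows of $\sum\pm X_x$, with signs that are piecewise constant in time.

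Up to order $t^M$, the series of $\cT_0^{-1}\cT$ is built from brackets of length at most $M$, each containing some $X_y$ with $y\in\Sigma$. Since $X_x$ and $X_{x'}$ commute for $|x-x'|\ge2$, these brackets do not involve sites outside $B$. Hence the series coincides with \eqref{word}.

Apply the Dyson expansions of $\cT$ and $\cT_0e^{sY}$ to a coordinate function $z$. The remainders are integrals of local functions of polynomial growth, composed with maps that preserve $\mu$. Therefore
\[
\|\cT z-\cT_0e^{sY}z\|\le C't^{M+1},
\]
uniformly in the flip times. It follows that $\|\mathcal R\|\le C'nt^{M+1}|G|_1$. Also $|\mathcal R|_k\le C'n^C|G|_k$; the support condition is what bounds the derivatives of the flow of $Y$. Now use \eqref{U3} and take $M$ large.
\end{proof}

Call a configuration of a box $B$ \emph{$\delta$-good} if all its coordinates are at most $1/\delta$ in modulus, and any $m$ consecutive momenta contain one with $|p|\ge\delta$. The other configurations have probability at most $C'|B|\delta^m$.

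\begin{lemma}\label{l:span}
On $\delta$-good configurations, every vector $Z$ tangent to the leaf of $B$ equals $\sum_Yc_YY$, where the sum runs over the fields of $\cY_m$ tangent to the leaves. The map $Z\mapsto c$ is linear. Its norm and its first derivatives are at most $C'(|B|/\delta)^C$, and its higher derivatives have polynomial bounds.
\end{lemma}

\begin{proof}
Call $p_y$ large if $|p_y|\ge\delta$. Remove the stretch components of $Z$ with the fields $D_{xy}/p_y$, where $p_y$ is a nearby large momentum and $D_{xx}=X_x$. Remove the components along the small momenta with $R_{xy}/p_y$. What remains is supported on the large momenta and is orthogonal to $p$. It is a combination of the $R_{yy'}$ between consecutive large momenta, with coefficients equal to partial sums divided by $p_yp_{y'}$. This bounds the least singular value from below. The least squares solution depends smoothly on the configuration and has the stated bounds.
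\end{proof}

\subsection{Rapid oscillations}

\begin{lemma}\label{l:high}
There is $C_0$ with the following property. Let $g$ depend on $[-5n,5n]$, with $|g|_0\le n^3$ and $|g|_j\le\exp(C_jn^{0.55})$ for all $j$. Suppose that $|\av{g\psi}|\le n^{-C_0}|\psi|_1$ for all $\psi$. Then
\[
|\cU(g)|\le C'\sqrt n\,(\log n)\,\|g\|+o(1).
\]
\end{lemma}

\begin{proof}
Let $J_K$ be convolution with a smooth product kernel at scale $1/K$, in the variables of $g$. For a large integer $M$ put $\mathcal J_K=1-(1-J_K)^M$. We use the scales $K_i=K_0^{2^i}$, where $K_0$ is a large power of $n$. We stop when $K_i$ exceeds $\exp(n^{0.6})$, which takes $O(\log n)$ steps.

At the last scale, $\cU(g-\mathcal J_Kg)\to0$ by \eqref{U3}. At the first scale, test the hypothesis with $\mathcal J_{K_0}^*\mathcal J_{K_0}g$, cut off where a coordinate exceeds $n$. This shows that $\|\mathcal J_{K_0}g\|^2\le n^{C-C_0}$. So $\cU(\mathcal J_{K_0}g)\to0$ if $C_0$ is large.

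It remains to bound $\cU(g_K)$ for $g_K=\mathcal J_{K^2}g-\mathcal J_Kg$. We have $\|g_K\|\le C'\|g\|+e^{-cn}$ and $|g_K|_k\le C'K^C$. Moreover
\begin{equation}\label{shell}
g_K=K^{-M}\sum_{|a|=M}\partial^aG_a,\qquad \sum_a|G_a|_0\le C'n^{M+3}.
\end{equation}
Put $\beta=K^{-c}$ and $\delta=\beta^c$, where $c$ is a small universal constant. Choose $K_0$ so that $\delta\le1/n$. Let $B$ extend $[-5n,5n]$ by $2m$ sites on each side. Let $\xi$ be a smooth cutoff supported on its $\delta$-good configurations and equal to $1$ on the $2\delta$-good ones. For large $m$, \eqref{U3} gives $|\cU((1-\xi)g_K)|\le1/K$.

Let $\eta$ be a smooth even probability density on $[-1,1]$ with nonnegative Fourier transform. For each field $Y$ of Lemma \ref{l:span} put
\[
Q_Y=\int e^{\beta sY}\eta(s)\,ds,\qquad\text{so that } 0\le Q_Y\le1 .
\]
For any $G$,
\[
(1-Q_Y)G=\tfrac12\int(1-e^{\beta sY})(1-e^{-\beta sY})G\;\eta(s)\,ds .
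\]
By Lemma \ref{l:move}, the value of $\cU$ on this function is at most
\[
C'\av{G(1-Q_Y)G}^{1/2}\le C'\big(\|G\|^2-\|Q_YG\|^2\big)^{1/2},
\]
plus an arbitrarily high power of $1/K$. Apply the $O(n)$ operators $Q_Y$ one after another to $\xi g_K$, and call their product $Q$. The total displacement is much smaller than $\delta$, so the support condition and the bound on $|\cdot|_k$ persist. The Cauchy--Schwarz inequality and telescoping give
\[
|\cU(\xi g_K-Q\xi g_K)|\le C'\sqrt n\,\|g_K\|+1/K .
\]

Finally, $Q\xi g_K$ is the average of $(\xi g_K)\circ\Phi_s$, where $\Phi_s$ is the composition of the flows and $s=(s_Y)$. On the relevant configurations,
\[
\partial_{s_Y}\Phi_s=\beta\big(Y+O(\beta\delta^{-C})\big).
\]
Any vector in the variables of $g$ extends to a tangent vector of the leaf of $B$, by adjusting one extra stretch and one extra large momentum. By Lemma \ref{l:span}, the Jacobian of $s\mapsto\Phi_s$, projected on the variables of $g$, has a right inverse of norm at most $C'\beta^{-1}\delta^{-C}$. So each derivative in \eqref{shell} can be converted into derivatives in $s$ and integrated by parts, at a cost $C'(\beta\delta)^{-C}$. For small $c$ this cost is at most $K^{1/4}$. Hence $|Q\xi g_K|_0\le C'K^{-M/2}$. For large $M$, \eqref{U3} gives $|\cU(Q\xi g_K)|\le1/K$. Sum over the scales.
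\end{proof}

\subsection{Relaxation inside blocks}

Let $b=\lfloor n^\varepsilon\rfloor$, where $\varepsilon>0$ is small. Cover $[-4n,4n]$ by consecutive blocks $B_1,\dots,B_I$ of $b$ sites, and add blocks $B_0$ and $B_{I+1}$. Let $\tilde\rho_x$ be the affine image of $\rho_x$ with mean zero and identity covariance. Put
\[
y_i=b^{-1/2}\sum_{x\in B_i}\tilde\rho_x\in\R^2.
\]
Let $\zeta$ be a product of smooth cutoffs of the $y_i$, each equal to $1$ for $|y_i|\le\log n$ and to $0$ for $|y_i|\ge2\log n$. By Lemma \ref{l:clt}, $\mu(\zeta\ne1)$ is smaller than every power of $n$.

\begin{lemma}\label{l:fast}
Let $B$ be one block, or a union of three consecutive blocks. Let $G$ be regular and supported in $\operatorname{supp}\zeta$, with $E_BG=0$. Then
\[
|\cU(G)|\le C'b^C\|G\|+O(n^{-10}).
\]
\end{lemma}

\begin{proof}
Write $G=\operatorname{div}Z$ by Lemma \ref{l:ell}. Let $\xi$ be the cutoff on the $\delta$-good configurations of $B$, with $\delta=1/b$. The field $Z$ is regular, so for large $m$ the term $\operatorname{div}((1-\xi)Z)$ contributes $O(n^{-10})$ by \eqref{U3}. By Lemma \ref{l:span}, $\operatorname{div}(\xi Z)=\sum_YYc_Y$, with regular $c_Y$ and
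\[
\|c_Y\|+\|Yc_Y\|\le C'b^C\|G\|.
\]
With $\beta=b^{-4}$ we have
\[
\beta\,Yc=(e^{\beta Y}-1)c-\int_0^\beta(e^{sY}-1)Yc\,ds .
\]
The coordinates in $B$ are $O(\sqrt b)$ on the support. So Lemma \ref{l:move} applies, with $M_0$ large.
\end{proof}

\subsection{Functions of the block sums}

By Lemma \ref{l:clt}, the density of $y_i$ equals $e^{-\Psi}$ on $\{|y|\le3\log n\}$. Here $\Psi$ is defined on $\R^2$, and $\Psi'(y)=y+d(y)$, where $d$ and all its derivatives are $O(b^{-1/3})$. Put
\[
\nabla_i=\partial_{y_i}-\partial_{y_{i+1}}\quad(1\le i<I),\qquad \nabla_0=\partial_{y_1},\qquad\nabla_I=\partial_{y_I}.
\]
For the measure $\prod_ie^{-\Psi(y_i)}dy_i$, the adjoint of $\nabla_i$ acts on $\R^2$-valued functions by
\[
\nabla_i^*H=\big(\Psi'(y_i)-\Psi'(y_{i+1})\big)\cdot H-\nabla_i\cdot H\qquad(1\le i<I).
\]
A block is \emph{central} if it meets $[-2n-1,2n+1]$.

\begin{lemma}\label{l:slow}
Suppose that $U(\nabla\tilde\rho_0)=0$. Let $g^s=\sum_i\nabla_i^*H^1_i$, where the $H^1_i$ are regular functions of the central $y_j$, supported where all these satisfy $|y_j|\le3\log n$, and the sum involves only central blocks. Assume that
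\[
\sum_i\|H_i^1\|^2\le\frac{C}{b^2n},\qquad\|g^s\|\le Cn^{-3/4}.
\]
If $\varepsilon$ is small, then $\cU(g^s)\to0$.
\end{lemma}

\begin{proof}
\textsc{Step 1 -- A slowly varying flux.} In this step, norms refer to the uniformly log-concave measure $\prod_{i=1}^Ie^{-\Psi(y_i)}dy_i$. Let $\cG=-\sum_{1\le i<I}\nabla_i^*\nabla_i$. On each plane $\sum y_i={\rm const}$ it has a spectral gap of order $I^{-2}$, and $g^s$ has mean zero there. Put
\[
\phi=\int_0^\infty e^{t\cG}g^s\,dt,\qquad H_i=\nabla_i\phi,\qquad H_0=H_I=0 .
\]
By convexity, the stochastic flow of $\cG$ contracts along these planes at a rate $cI^{-2}$. Its other derivatives grow at most polynomially in $t$ and $n$. So the derivatives of $\phi$ are bounded by polynomials in $n$ and $y$. We have $g^s=\sum\nabla_i^*H_i$ and
\[
\|H\|^2:=\sum_i\|H_i\|^2\le\sum_i\|H_i^1\|^2.
\]

Differentiating $-\cG\phi=g^s$ gives the Helffer--Sj\"ostrand equation
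\[
-\cG\,\partial_{y_j}\phi+\Lambda_j=\partial_{y_j}g^s,\qquad\Lambda_j=\Psi''(y_j)(H_j-H_{j-1}).
\]
Hence $-\cG H_j+\Lambda_j-\Lambda_{j+1}=\nabla_jg^s$. Multiply by $H_j$, integrate and sum. Convexity gives
\[
\sum_{1\le i,j<I}\|\nabla_jH_i\|^2\le\|g^s\|^2 .
\]

We also need the two end derivatives. Let $O=\{j\le I/8\}$. Multiply instead by $\vartheta_j^2H_j$, where $\vartheta=1$ on $O$, $\vartheta_j=0$ for $j\ge I/5$, and $|\vartheta_{j+1}-\vartheta_j|\le C/I$. The source vanishes on the support of $\vartheta$. We obtain the Caccioppoli inequality
\[
\sum_{j\in O}\Big(\|\Lambda_j\|^2+\sum_{1\le i<I}\|\nabla_iH_j\|^2\Big)\le CI^{-2}\|H\|^2 .
\]
Let $\bar\partial=|O|^{-1}\sum_{j\in O}\partial_{y_j}$. Then $\cG\bar\partial\phi=|O|^{-1}\sum_O\Lambda_j$ has norm at most $CI^{-3/2}\|H\|$. By the spectral gap, $\sum_i\|\bar\partial H_i\|^2\le C\|H\|^2/I$. The difference $\nabla_0-\bar\partial$ is a combination of the $\nabla_j$, $j\in O$, with bounded coefficients. It therefore obeys the same bound. The right end is symmetric.

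Now multiply each $H_i$ by $\zeta$. This changes everything by negligible functions, and the norms become $L^2(\mu)$ norms. With $\mathsf D_i^2=\sum_{j=0}^I\|\nabla_jH_i\|^2$ we have shown that
\begin{equation}\label{HD}
\sum_i\|H_i\|\le Cb^{-3/2},\qquad\sum_i\mathsf D_i\le C\sqrt n\,n^{-3/4}.
\end{equation}

\textsc{Step 2 -- A microscopic representation.} We write
\begin{equation}\label{score}
\Psi'(y_i)-\Psi'(y_{i+1})=\sum_{z\in B_i\cup B_{i+1}}X_z\fF_{i,z}.
\end{equation}
The linear part is
\[
y_i-y_{i+1}=-b^{-1/2}\sum_za_i(z)\,\theta_z\nabla\tilde\rho_0,
\]
where $0\le a_i\le b$ is a tent function. By Lemma \ref{l:abel} and \eqref{rot}, $\nabla\tilde\rho_0=X_0F_0+X_1F_1$ with fixed $F_0,F_1\in\cC$.

For $d(y_i)-d(y_{i+1})$, slide a window of $b$ sites from $B_i$ to $B_{i+1}$, one site at a time. Two consecutive windows lie in an interval of $b+1$ sites. Each window sum is the total of this interval minus the contribution of one stretch and one momentum. Move first the omitted stretch and then the omitted momentum across the interval, one step at a time.

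A step of the stretch changes $d$ by $k(r_{z+1})-k(r_z)$. The function $k$ depends on the total and on the omitted momentum, and both are invariant under $X_z$. So Lemma \ref{l:abel} applies. A step of the momentum is of the form \eqref{rot}. In all there are $O(b^2)$ steps. For each, the resulting function $F$ and $\Gamma_zF$ are bounded by $b^{-1/2}b^{-1/3}$ times a fixed polynomial in a bounded number of coordinates. This proves \eqref{score}.

\textsc{Step 3 -- Evaluation.} By \eqref{score},
\[
\nabla_i^*H_i=\sum_zX_z(\fF_{i,z}\cdot H_i)+G_i,\qquad G_i=-\nabla_i\cdot H_i-\sum_z\fF_{i,z}\cdot X_zH_i .
\]
The field $X_z$ annihilates $H_i$ unless $z$ is the last site of a block $B_j$. In that case $X_zH_i$ is $\nabla_jH_i$ times a normalized current, up to negligible terms. Hence $\|G_i\|\le b^C\mathsf D_i$, again up to negligible terms. As a difference of divergences, $G_i$ has zero mean on the leaves of $B_i\cup B_{i+1}\cup B_{i+2}$. So Lemma \ref{l:fast} applies to it.

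The functions $X_zH_i$ are orthogonal for different $z$, by parity. So their sum over all $z$, or over all but one, has norm at most $b^C\mathsf D_i$. By \eqref{Gam}, \eqref{U1} and \eqref{U2},
\[
\cU(\nabla_i^*H_i)=\sum_z\av{w_z\,\Gamma_z\fF_{i,z}\cdot H_i}+O(b^C\mathsf D_i+n^{-10}).
\]
By \eqref{HD} the errors sum to $o(1)$ if $\varepsilon$ is small.

By Lemma \ref{l:clt}, $\|PH_i\|\le C'\|H_i\|$ for any fixed polynomial $P$ in a bounded number of coordinates. So the terms that come from $d$ contribute at most $C'b^{7/6}\|H_i\|$. The linear part contributes
\[
-b^{-1/2}\sum_za_i(z)\av{\theta_z(w_0\Gamma_0F_0+w_1\Gamma_1F_1)\cdot H_i}.
\]
The function in parentheses has mean $U(\nabla\tilde\rho_0)=0$. Replace $w$ by a bounded local function within distance $\delta$ in $L^2$. This costs $C\delta b^{3/2}\|H_i\|$. The new summands have finite range of dependence and mean $O(\delta)$, so they contribute at most $(C\delta b^{3/2}+C_\delta b)\|H_i\|$. By \eqref{HD}, $\limsup|\cU(g^s)|\le C\delta$.
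\end{proof}

\subsection{Conclusion}

Let $f$ be a smooth, compactly supported local function, odd at $0$. Put $\bar f=n^{-1}\sum_{|x|\le n}\theta_xf$. Let $L_0$ be the generator of the closed box on $[-2n,2n]$. With $\lambda=n^{-1/2}$ and $t_n=n^{1/2}\log^2n$, define
\[
v=\int_0^{t_n}e^{-\lambda t}e^{tL_0}\bar f\,dt,\qquad g=\bar f+L_0v=\lambda v+e^{-\lambda t_n}e^{t_nL_0}\bar f .
\]
The function $v$ differs from $(\lambda-L_0)^{-1}\bar f$ by less than any power of $n$. If $v^x$ is its odd part at $x$, the energy identity gives
\[
\lambda\|v\|^2+\sum_x\|v^x\|^2\le C/n,\qquad\|g\|\le Cn^{-3/4}.
\]
Also $|g|_0\le C$ and $|g|_j\le\exp(C_jn^{0.55})$. The derivatives of $v$ at the ends of its box are exponentially small. By \eqref{U1} and \eqref{U2},
\begin{equation}\label{goal}
\cU(g)\to2\av{wf}.
\end{equation}

Let $z_i$ be the last site of $B_i$. Choose the offset of the blocks so that $\sum_i\|v^{z_i}\|^2\le C/(bn)$. Flips and fields $X_x$ with $x\ne z_i$ annihilate functions of $y$. Integrating by parts, we get
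\[
\bar g:=\mu(g\,|\,y)=\sum_i\nabla_i^*H_i^0,\qquad H^0_i=-\mu\big(v^{z_i}X_{z_i}y_i\,\big|\,y\big).
\]
The sum runs over the $z_i$ that index momenta of the box of $L_0$, and the adjoints are taken for the law of $y$. Let $\zeta_c$ be the part of $\zeta$ that involves the central blocks. Since $X_{z_i}y_i$ is $b^{-1/2}$ times a current, Lemma \ref{l:clt} gives $\sum\|\zeta_cH_i^0\|^2\le C/(b^2n)$.

Let $K$ be a large power of $n$, and let $q$ be the density of the central $y_j$. Define $H_i^1$ by convolving $\zeta_cH_i^0q$ at scale $1/K$ in these variables and dividing by $q$. Then $g^s=\sum\nabla_i^*H_i^1$ is obtained from $\zeta_c\bar g$ by the same operation, up to a negligible function. It satisfies the hypotheses of Lemma \ref{l:slow}. Hence $\cU(g^s)\to0$.

Next put $g'=J_Kg$ and
\[
g^f=\zeta\big(g'-\mu(g'|y)\big)=\sum_i\zeta\,E_{B_1}\cdots E_{B_{i-1}}(1-E_{B_i})g'.
\]
The summands are regular and orthogonal. By Lemma \ref{l:fast},
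\[
|\cU(g^f)|\le C'b^C\sqrt n\,\|g'\|+o(1)\to0 .
\]

Finally, consider
\[
g-g^f-g^s=(1-\zeta)g+\zeta(g-g')+\zeta\,\mu(g'-g\,|\,y)+(\zeta\bar g-g^s).
\]
Test it against $\psi$ and move the convolutions onto $\psi$. By Lemma \ref{l:ell}, $\psi\mapsto\zeta\mu(\psi|y)$ has polynomial norm on $C^1$. So the result is at most $n^CK^{-1}|\psi|_1$. For large $K$, Lemma \ref{l:high} applies and gives
\[
|\cU(g-g^f-g^s)|\le C'\sqrt n\,(\log n)\,n^{-3/4}+o(1)\to0 .
\]
By \eqref{goal}, $\av{wf}=0$. Such $f$ are dense among the functions odd at $0$, so $w=0$. \qed

\appendix

\section{Microcanonical measures}

\begin{lemma}\label{l:ell}
Let $B$ be a box with $\ell$ stretches. Let $g$ be smooth, supported on leaves of excess at least $1$ and energy at most $\ell^2$. It may depend on other variables as parameters. Then $|E_Bg|_k\le\ell^{C_k}|g|_k$. If $E_Bg=0$, then $g=\operatorname{div}Z$ for a smooth field $Z$, tangent to the leaves and supported on the same leaves, with
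\[
\|Z\|+\|D^{\rm tan}Z\|\le\ell^C\|g\|,\qquad|Z|_k\le\ell^{C_k}|g|_{k'} .
\]
Here $k'$ depends only on $k$, and the divergence refers to the Gibbs measure. For any compact family of leaves of positive excess, the same holds with constants that depend on the family.
\end{lemma}

\begin{proof}
On the hyperplane of given total stretch, the energy $H$ is uniformly convex. On a leaf of excess $\mathsf e$, $|DH|$ is comparable to $\sqrt{\mathsf e}$, and the principal curvatures are comparable to $1/\sqrt{\mathsf e}$. So the Ricci curvature is at least $c/\mathsf e$. The microcanonical measure is proportional to the surface measure divided by $|DH|$. Solve $\Delta\phi=g/|DH|$ on each leaf, and set $Z=|DH|\,D^{\rm tan}\phi$.

The Lichnerowicz bound and Bochner's formula give the $L^2$ estimates. The gradient bound for the heat semigroup under positive curvature \cite{BGL} gives $|D^{\rm tan}\phi|_0\le\ell^C|g|_0$. Higher tangential derivatives follow from Schauder estimates in charts of radius $\ell^{-C}$. Their constants are polynomial in the dimension, as one sees from the Gaussian kernel.

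For transversal derivatives, use the two normal fields that lift the derivatives in the total stretch and energy. They map leaves to leaves, and their coefficients have polynomial bounds. Their commutators with $\Delta$ are tangential operators of second order. Induction gives the bounds on $Z$. Differentiating $E_Bg$ along the same fields gives the first assertion.
\end{proof}

We also use the following standard consequences of the local central limit theorem \cite{BR}. They follow by exponential tilting and Fourier inversion, as in \cite{GOVW}, because the characteristic function of $\rho_0$ decays like a negative power.

\begin{lemma}\label{l:clt}
\begin{enumerate}
\item[(i)] Let $g$ be continuous, local and of polynomial growth. As a box grows, the microcanonical averages of $g-\hat g(\rho^\ell)$ and of $|\bar g^\ell-\hat g(\rho^\ell)|$ tend to zero, uniformly for $\rho^\ell$ in bounded subsets of $\overline\cO$.
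\item[(ii)] Fix $\rho\in\cO$ and $b=\lfloor n^\varepsilon\rfloor$. On $\{|y|\le4\log n\}$, minus the logarithm of the density of a normalized block sum equals $|y|^2/2$ plus a constant plus a remainder. The remainder and each of its derivatives are $O(b^{-1/2}\log^Cn)$. Given such a value of $y$, each coordinate has bounded moments of every order. The probability that $|y|>\log n$ is at most $e^{-c\log^2n}$.
\end{enumerate}
\end{lemma}

Cutting off the remainder in (ii) between the radii $3\log n$ and $4\log n$ gives the function $\Psi$ of Section \ref{s:liou}.

\end{document}
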